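# Fano manifolds whose pseudoindex is at least half the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the index of a complex Fano $n$-fold equals its pseudoindex $\iota$ whenever $\iota\ge n/2+1$. This bound is sharp. We also complete the classification of Fano $n$-folds with $\iota\ge n/2$ and Picard number $\rho\ge2$. For $n\ge 6$ this extends Watanabe's classification for $\iota\ge n-2$, $\rho\ge2$ in two ways: the hypothesis on $\rho$ can be dropped, or $n-2$ can be lowered to $n/2$.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a Fano manifold of dimension $n$ and Picard number $\rho$. The *degree* of a curve on $X$, or of a morphism $\mathbb P^1\to X$, means its anticanonical degree. The *index* $i_X$ is the largest integer dividing $-K_X$ in $\operatorname{Pic}X$. The *pseudoindex* $\iota=\iota_X$ is the least degree of a rational curve. Clearly $i_X$ divides $\iota_X$.

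### Previous results

Fano manifolds with $i_X\ge n-2$ are classified: they are $\mathbb P^n$, the quadric $Q^n$, and the del Pezzo and Mukai manifolds (Kobayashi–Ochiai, Fujita, Mukai; see [IP]). Those with $i_X=n/2$ and $\rho\ge2$ are also classified [Wi2, Oc1]. For the pseudoindex, the following is known.

* If $\iota\ge n$, then $X$ is $\mathbb P^n$ or $Q^n$ [CMSB, Mi, DH].
* If $\rho\ge2$, then $\iota\le n/2+1$ [Wi1], with equality only for $(\mathbb P^{n/2})^2$ [Oc2]. The case $\rho\ge 2$, $\iota=(n+1)/2$ is classified in [Wa2].
* Watanabe [Wa1, Theorem 1.4] classified the case $n\ge4$, $\rho\ge2$, $\iota\ge n-2$.
* He later classified the case $\iota=n/2$, assuming that $X$ has a birational elementary contraction [Wa3].
* The generalized Mukai conjecture $\rho(\iota-1)\le n$ was recently proved in [OA]. Li [Li] proved K. Fujita's conjectural classification for $\rho(\iota-1)\ge n-1$.

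These results do not cover $\rho=1$ with $\iota=n-1$ or $n-2$, which [Wa1, Wa3] record as open. Nor do they cover $\iota=n/2\ge3$ with two contractions of fibre type.

### New results

**Theorem A.** *Let $X$ be a Fano $n$-fold with $\iota_X\ge n/2+1$. Then:*

1. *the degree of every rational curve on $X$ is divisible by $\iota_X$;*
2. *$i_X=\iota_X$.*

The bound is sharp, since $\mathbb P^{r-1}\times\mathbb P^r$ has pseudoindex $r=(n+1)/2$ and index $1$.

**Theorem B.** *Let $X$ be a Fano manifold of dimension $2r\ge6$ with $\rho\ge2$. Then $\iota_X\ge r$ if and only if $X$ is one of the following:*

* *(a) a manifold of index $r$, as classified in [Wi2, Oc1];*
* *(b) $\mathbb P^r\times\mathbb P^r$, $\ \mathbb P^r\times Q^r$, $\ \mathbb P^{r-1}\times\mathbb P^{r+1}$ or $\mathbb P^{r-1}\times Q^{r+1}$;*
* *(c) a smooth divisor of bidegree $(1,1)$ in $\mathbb P^r\times\mathbb P^{r+1}$;*
* *(d) the blow-up of $\mathbb P^{2r}$ along a linear $\mathbb P^{r-1}$ or a linear $\mathbb P^{r-2}$.*

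For $r=2$ this is the list of fourfolds in [Wa1], once $\mathbb P^2\times Q^2=\mathbb P^2\times\mathbb P^1\times\mathbb P^1$ is added to the list printed there. Together with [Wa1, Wa2], Theorem B completes the classification for $\iota\ge n/2$, $\rho\ge2$, $n\ge 4$.

**Corollary C.** *Let $X$ be a Fano $n$-fold.*

1. *If $n\ge4$ and $\iota_X=n-1$, then $X$ is a del Pezzo manifold.*
2. *If $n\ge6$ and $\iota_X\ge n-2$, then $X$ is $\mathbb P^n$, $Q^n$, a del Pezzo manifold or a Mukai manifold.*
3. *If $n\ge6$, $\rho\ge2$ and $\iota_X\ge n-3$, then $X$ is one of the sixfolds of Theorem B, or*
$$\mathbb P^3\times\mathbb P^4,\quad \mathbb P^3\times Q^4,\quad \mathbb P(T_{\mathbb P^4}),\quad \mathrm{Bl}_{\mathbb P^2}\mathbb P^7,\quad \mathbb P^4\times\mathbb P^4 .$$

We do not settle the case $\rho=1$, $\iota=n-2$ for $n=4,5$.

**Dependence on recent work.** The step from A(1) to A(2) uses the integral Hodge conjecture for one-cycles on rationally connected varieties, proved in the recent preprints [IH, TX]. Theorem A(1) and all of §4 are independent of these preprints. In Theorem B they are needed only to show that a product $\mathbb P^{r-1}\times Z$ with $\iota_Z=r$ has index $r$. For $r=3$, hence for Corollary C(3), the earlier theorem [HV] suffices. We do not use [OA] or [Li].

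## 2. Results used

A *family* of rational curves on a projective variety $Y$ is an irreducible component $W$ of $\operatorname{RatCurves}^n(Y)$. It is *unsplit* if it is proper. Facts (F1)–(F4) are standard and are in [Ko, Chapters II, IV, V], except for the statement from [CMSB].

**(F1)** The members of a family that is not unsplit are numerically equivalent to a sum of at least two rational curves. So on a Fano manifold, families of degree $<2\iota$ are unsplit, and every rational curve is numerically a sum of members of unsplit families.

**(F2)** Let $\dim Y=d$. A rational curve $\Gamma$ in the smooth locus of $Y$ lies in a family of dimension at least $d-3-K_Y\cdot\Gamma$.

If $W$ is unsplit with universal curve $U$, then $U\times_WU\to Y\times Y$ has finite fibres off the diagonal (bend-and-break). Hence $\dim W\le 2d-2$. In particular, unsplit families on a Fano $n$-fold have degree at most $n+1$.

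If $Y$ is normal and $W$ is unsplit of dimension $2d-2$, then $Y\cong\mathbb P^d$ and $W$ is the family of lines [CMSB, Theorem 0.1].

**(F3)** A Fano $n$-fold is simply connected and has a dominating family of degree at most $n+1$. Any two of its points lie on a free rational curve. A general member of a dominating family is free and avoids any given closed subset of codimension at least two.

**(F4)** (Kollár–Miyaoka–Mori; [Ko, II.7.9].) Let $f:\mathbb P^1\to X$ be a morphism to a projective manifold. Attach sufficiently many free rational curves (the *teeth*) at distinct points of $\mathbb P^1$ (the *handle*). Then some subcomb, consisting of the handle and at least one tooth, is smoothable.

**(F5)** An extremal contraction $X\to Y$ of a Fano manifold has a section over the normalization of any curve in $Y$ [HM, Corollary 1.10 of the arXiv version].

**(F6)** [HN, Theorem 1.3.] Let $\varphi:X\to Y$ be an elementary Mori contraction of fibre type of a manifold. Suppose its general fibre has dimension $f$ and its length is $f+1$. If $\varphi$ is equidimensional, it is a $\mathbb P^f$-bundle over a manifold. Otherwise there is a $\mathbb P^f$-bundle $X'\to Y'$ of manifolds with compatible birational morphisms $X'\to X$ and $Y'\to Y$.

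**(F7)** Let $X$ be a rationally connected projective manifold. Every one-cycle on $X$ is rationally equivalent to an integral combination of rational curves [TZ, Theorem 1.3]. The group $H_2(X,\mathbb Z)$ is generated by classes of curves [IH]; see [TX] for the $\ell$-adic statement and [HV] for Fano fourfolds.

## 3. Proof of Theorem A

We compactify spaces of morphisms by tuples of polynomials. Connectedness arguments in such spaces were used for complete intersections in [TZ]. We show that, in a certain range of degrees, a curve can break only into two pieces of equal degree. We then show that two different small degrees would produce an unequal breaking.

Embed $X\subset\mathbb P^N$ by a very ample multiple $-kK_X$. For $\delta>0$, let $\mathbf P_\delta$ be the projective space of nonzero $(N+1)$-tuples of sections of $\mathcal O_{\mathbb P^1}(k\delta)$, up to a common scalar. In an affine coordinate $t$, such a tuple is
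$$s=a_0+a_1t+\dots+a_{k\delta}t^{k\delta},\qquad a_j\in\mathbb C^{N+1}.$$
A *base point* of $s$ is a common zero of its entries on $\mathbb P^1$. Its *multiplicity* is their least order of vanishing there. Removing the base points gives a morphism $\bar s:\mathbb P^1\to\mathbb P^N$.

The morphisms $\mathbb P^1\to X$ of degree $\delta$ form a locally closed subset $M_\delta\subset\mathbf P_\delta$. Let $\overline M_\delta$ be its closure. Each irreducible component of $\overline M_\delta$ is $PGL_2$-invariant and has dimension at least $n+\delta$ [Ko, II.1.2].

**Lemma 3.1.** *Let $S\to B$ be a flat projective family of curves over a smooth pointed curve $(B,0)$. Let $s$ be a tuple of sections of a line bundle on $S$. Suppose that, for $b\neq0$, it has no base point on $S_b$ and maps $S_b$ into $X$. If a smooth point $p$ of $S_0$ is an isolated base point of $s|_{S_0}$, then its multiplicity $\mu$ is at least $k\iota$.*

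*Proof.* The surface $S$ is smooth at $p$. Blow up points over $p$ until the base ideal becomes $\mathcal O(-E)$, with $E$ exceptional. Let $g$ be the resulting morphism to $X$, defined near the exceptional locus. Write the total transform of $S_0$ as $S_0'+G$, where $S'_0$ is the strict transform. Then
$$\mu=E\cdot S_0'=-E\cdot G=g^*\mathcal O(1)\cdot G .$$
Since $G$ is an effective sum of rational curves and $\mu>0$, we get $\mu\ge k\iota$. ∎

Call $s\in\mathbf P_\delta$ *admissible* if it satisfies the equations of $X$ and all its base points have multiplicity at least $k\iota$. By Lemma 3.1, every element of $\overline M_\delta$ is admissible.

**Lemma 3.2.** *Let $\delta<3\iota$. An admissible $s\in\mathbf P_\delta$ with a base point has either exactly one base point and $\deg\bar s<2\iota$, or exactly two base points and $\bar s$ constant. These tuples form a set of dimension at most $2n+2$.*

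*Proof.* The first statement holds because $k\delta$ equals $k\deg\bar s$ plus the sum of the multiplicities.

The tuples with $\bar s$ constant therefore depend on at most $n+2$ parameters. A nonconstant morphism of degree $<2\iota$ is birational onto a member of an unsplit family. By (F2), such morphisms depend on at most $(2n-2)+3$ parameters. The position of the base point adds one more. ∎

**Proposition 3.3.** *Let $n+3\le\delta<3\iota$. If $s\in\overline M_\delta$ has a base point of multiplicity $\mu<k\delta$, then $\mu=k\delta/2$.*

*Proof.* Let $M$ be an irreducible component of $\overline M_\delta$ containing $s$, so $\dim M\ge2n+3$. Let $\Lambda\subset M$ be the set of tuples with base points at both $0$ and $\infty$, that is, with $a_0=a_{k\delta}=0$.

On $M$, the vectors $a_0$ and $a_{k\delta}$ lie in the affine cone over $X$. Choose $n+1$ linear forms with no common zero on $X$. Applying them to $a_0$ and $a_{k\delta}$ shows that $\Lambda$ is cut out of $M$ by $2n+2$ linear equations. An irreducible projective variety meets any linear space of codimension less than its dimension in a connected set [La, Theorem 3.3.3]. Hence $\Lambda$ is connected.

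By Lemma 3.2, every element of $\Lambda$ is a monomial $a\,t^j$. Monomials with different exponents lie in disjoint linear subspaces, so $j$ is constant on $\Lambda$.

Move the given base point to $0$, so that $s=a_\mu t^\mu+\cdots$ with $a_\mu\ne0$. Substituting $\varepsilon t$ for $t$ and letting $\varepsilon\to0$ gives $a_\mu t^\mu\in\Lambda$. The involution $t\mapsto1/t$ then gives $a_\mu t^{k\delta-\mu}\in\Lambda$. Thus $\mu=k\delta-\mu$. ∎

In the next proposition, $f$ need not be free or unobstructed.

**Proposition 3.4.** *Suppose $X$ has a dominating family of rational curves of degree $d$. Let $f\in M_e$, where $n+3\le d+e<3\iota$. Then $t^{kd}f\in\overline M_{d+e}$.*

*Proof.* **Step 1.** *If $g$ lies in an irreducible component of some $M_{e'}$ whose curves dominate $X$, then $t^{kd}g\in\overline M_{d+e'}$.*

The assertion is a closed condition on $g$. So we may assume that $g$ is free and that $g(0)$ is a general point. Attach a free curve of degree $d$ at $g(0)$. This gives a morphism $h$ to $X$ from the central fibre of $\mathrm{Bl}_{(0,0)}(\mathbb P^1\times\mathbb A^1)\to\mathbb A^1$.

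Both components are free, so $H^1(h^*T_X)=0$. Hence $h$ extends to the nearby fibres after an étale base change. The limit in $\mathbf P_{d+e'}$ of these morphisms agrees with $g$, and has no base point, away from $0$. It is therefore $t^{kd}g$.

**Step 2.** *We put $f$ on a comb that deforms to curves as in Step 1.*

There are countably many components of the spaces $M_{e'}$ whose curves do not dominate $X$. Choose $x\in X$ outside the closures of their loci. By (F3), we can attach to $f$ arbitrarily many free teeth passing through $x$, at points other than $0$.

By (F4), there are a flat projective family $\pi:S\to(B,0)$ and a morphism $F:S\to X$ with the following properties. The central fibre is a comb with handle $f$ and at least one of these teeth. The other fibres are $\mathbb P^1$. Let $c$ be the total degree of the teeth of $S_0$.

After an étale base change and shrinking, $\pi$ has a section $\Sigma$ through the point $0$ of the handle and is trivial over $B^*=B\setminus\{0\}$. The morphisms $F_b$, for $b\in B^*$, lie in one component of $M_{e+c}$. The closure of its locus contains $x$, so its curves dominate $X$.

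**Step 3.** *We specialize to the comb.*

Put $\mathcal L=F^*\mathcal O(1)\otimes\mathcal O_S(kd\,\Sigma)$. It has nonnegative degree on every component of every fibre. So $\pi_*\mathcal L$ is locally free and commutes with base change. Let $\mathbf P\to B$ be the bundle of lines in $(\pi_*\mathcal L)^{\oplus(N+1)}$. Multiplying the tuple defining $F$ by the canonical section of $\mathcal O(kd\,\Sigma)$ gives a section $\sigma:B\to\mathbf P$. The restriction of $\sigma(0)$ to the handle is $t^{kd}f$.

After shrinking $B$, we have $\mathbf P|_{B^*}=\mathbf P_{d+e+c}\times B^*$. By Step 1, $\sigma(B^*)\subset M\times B^*$ for some irreducible component $M$ of $\overline M_{d+e+c}$. Let $\mathcal M$ be the closure of $M\times B^*$ in $\mathbf P$. Let $T$ be an irreducible component of its central fibre containing $\sigma(0)$. Then
$$\dim T=\dim M\ge n+d+e+c .$$
Replace $T$ by an open neighbourhood of $\sigma(0)$ in $T$ whose elements have no base points on the teeth and define free morphisms on the teeth.

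**Step 4.** *We discard the teeth.*

Restriction to the handle gives a morphism $\operatorname{res}:T\to\mathbf P_{d+e}$. An element of $T$ is determined by its image under $\operatorname{res}$ and the morphisms it defines on the teeth, because the scalars are fixed by matching at the nodes. Free morphisms of degree $c'$ with one prescribed value form a space of dimension $c'$. So the fibres of $\operatorname{res}$ have dimension at most $c$, and
$$\dim\operatorname{res}(T)\ge n+d+e\ge2n+3 .$$

Each point of $T$ is a limit, along a curve in $\mathcal M$, of morphisms to $X$. By Lemma 3.1, all elements of $\operatorname{res}(T)$ are admissible. By Lemma 3.2, a general element of the irreducible set $\operatorname{res}(T)$ has no base point, so it lies in $M_{d+e}$. Hence $t^{kd}f=\operatorname{res}(\sigma(0))\in\overline M_{d+e}$. ∎

**Proof of Theorem A.** By (F1) and (F2), for (1) it suffices to show that no rational curve has degree in the interval $(\iota,n+1]$. Suppose that one does.

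Choose a dominating family of degree $d\le n+1$. If $d>\iota$, let $f$ parametrize a rational curve of degree $e=\iota$. If $d=\iota$, let $f$ parametrize one of degree $e\in(\iota,n+1]$. In both cases $d\ne e$, and $2\iota\ge n+2$ gives
$$n+3\le2\iota+1\le d+e\le\iota+n+1<3\iota .$$
By Proposition 3.4, $t^{kd}f\in\overline M_{d+e}$. Proposition 3.3 then gives $d=e$, a contradiction. This proves (1).

By (1) and (F7), $-K_X$ takes values in $\iota\mathbb Z$ on $H_2(X,\mathbb Z)$. Since
$$\operatorname{Pic}X=H^2(X,\mathbb Z)=\operatorname{Hom}(H_2(X,\mathbb Z),\mathbb Z),$$
the class $-K_X$ is divisible by $\iota$. This proves (2). ∎

## 4. Two contractions of fibre type

**Theorem 4.1.** *Let $X$ be a Fano $n$-fold with $\rho=2$, $\iota\ge3$ and $n\le2\iota$. Suppose that both elementary contractions $\varphi_i:X\to Y_i$ are of fibre type. Then one of the following holds:*

1. *$X\cong Y_1\times Y_2$;*
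2. *$X$ is a divisor of bidegree $(1,1)$ in $\mathbb P^\iota\times\mathbb P^\iota$ or in $\mathbb P^\iota\times\mathbb P^{\iota+1}$;*
3. *$n=2\iota$ and $i_X=\iota$.*

### Setup

Throughout, $\{i,j\}=\{1,2\}$. Let $R_i$ be the ray contracted by $\varphi_i$. Put $d_i=\dim Y_i$ and $f_i=n-d_i$. Since $\varphi_j$ is finite on the fibres of $\varphi_i$, we have $f_1+f_2\le n$.

General fibres are Fano. So there is a dominating family with class in $R_i$ and degree $\lambda_i\le f_i+1$. Let $C_i$ be a general member. Since $f_j\ge\iota-1$,
$$\iota\le\lambda_i\le f_i+1\le n-\iota+2\le \iota+2<2\iota. \tag{4.1}$$
The curves $C_i$ move in dominating families and span $N_1(X)$. Therefore:

$(*)$ *A nonzero effective divisor $D$ has $D\cdot C_1\ge0$ and $D\cdot C_2\ge 0$, and these are not both zero.*

Define $L_i\in N^1(X)_{\mathbb Q}$ by $L_i\cdot C_i=0$ and $L_i\cdot C_j=1$. It is the pullback of an ample $\mathbb Q$-class on $Y_i$, also written $L_i$. We have $-K_X\equiv\lambda_2L_1+\lambda_1L_2$.

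A prime divisor not dominating $Y_i$ is trivial on $R_i$. By the contraction theorem, it is the pullback of an effective Cartier divisor on $Y_i$, which must be prime. This has three consequences:

* $Y_i$ is locally factorial.
* There is an open set $X^\circ$, with complement of codimension at least two, on which both $\varphi_i$ are smooth and map into the smooth loci $Y_i^{\rm reg}$. By (F3), both $C_1$ and $C_2$ lie in $X^\circ$.
* $\varphi_i^{-1}(Y_i^{\rm reg})$ is simply connected. Since the fibres are connected, so is $Y_i^{\rm reg}$.

Define integers $m_i=(K_X-\varphi_i^*K_{Y_i})\cdot C_j$. Then
$$-K_{Y_i}\equiv(\lambda_j+m_i)L_i. \tag{4.2}$$

**Lemma 4.2.** *We have $m_i\ge0$. If $m_i=0$, then $X\cong Y_1\times Y_2$.*

*Proof.* Take $i=1$. On $X^\circ$, let $\mathcal T=\ker d\varphi_1$. The map $\theta=d\varphi_2:\mathcal T\to\varphi_2^*T_{Y_2}$ is generically injective.

Let $F=\varphi_2^{-1}(y)$ be a general fibre. The complement of $X^\circ$ in $F$ has codimension at least two. So $\wedge^{f_1}\theta$ gives a nonzero tuple of sections of $(K_X-\varphi_1^*K_{Y_1})|_F$. Hence $m_1\ge0$.

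Suppose $m_1=0$. This line bundle is then numerically trivial and has a nonzero section. So it is trivial, and the tuple is constant. Thus $\theta$ is injective at every $x\in F\cap X^\circ$, and its image $\mathcal D_y\subset T_yY_2$ does not depend on $x$. We obtain a distribution $\mathcal D$ of rank $f_1$ on an open subset of $Y_2$.

For general $x\in X$, put $Z_x=\varphi_2(\varphi_1^{-1}(\varphi_1(x)))$. This variety is irreducible of dimension $f_1$. It contains a germ of an $f_1$-dimensional integral manifold of $\mathcal D$ through $\varphi_2(x)$. Such a germ is unique, so $Z_x$ depends only on $\varphi_2(x)$. By definition, it also depends only on $\varphi_1(x)$.

By $(*)$ applied to polar divisors, a rational function constant on the general fibres of both contractions is constant. So the rational map $x\mapsto Z_x$ to $\operatorname{Chow}(Y_2)$ is constant. Since $\varphi_2(x)\in Z_x$, we get $Z_x=Y_2$ and $f_1=d_2$.

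Now $\Phi=(\varphi_1,\varphi_2):X\to Y_1\times Y_2$ is finite and surjective, and it is étale along $F\cap X^\circ$. By purity, $F\to Y_1$ is étale over the simply connected $Y_1^{\rm reg}$, so it is birational. Thus $\Phi$ is finite and birational onto a normal variety, hence an isomorphism. ∎

### Non-extremal families

The next lemma is in the spirit of the comparison lemma of [PSW] and of [ACO, Lemma 5.4].

**Lemma 4.3.** *Let $W$ be an unsplit family whose class is not in $R_1\cup R_2$. Then*
$$n=6,\qquad \iota=\deg W=3,\qquad f_1=f_2=2.$$
*Moreover, for each $i$, every irreducible component of a fibre of $\varphi_i$ meeting $\operatorname{Locus}(W)$ is a surface, and $\operatorname{Locus}(W)$ contains a fourfold dominating $Y_i$.*

*Proof.* Let $A_1,A_2$ be the positive multiples of $L_1,L_2$ having degree $1$ on $W$. Then $A=A_1+A_2$ is ample. Let $U\to W$ be the universal curve, with evaluation $q:U\to X$.

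Let $F$ be a component of a fibre of $\varphi_i$ meeting $q(U)$, and let $T$ be a component of $q^{-1}(F)$. Since $X$ is smooth and $\dim U\ge n+\deg W-2$, we have $\dim T\ge\dim F+\deg W-2$.

Consider the $\mathbb P^1$-bundle $\pi:P=T\times_WU\to T$, with evaluation $e:P\to X$. On its tautological section, $e$ equals $q$. The class $e^*(A_j-A_i)$ has degree zero on the fibres of $\pi$, so it is the pullback of its restriction to this section. Since $q^*A_i\equiv0$ on $T$, we obtain
$$2e^*A_j\equiv e^*A+\pi^*q^*A .$$
By (F2), the map $(q\pi,e):P\to X\times X$ is generically finite. So $e^*A_j$ is big, and $\varphi_j\circ e$ is generically finite onto its image. Hence
$$\iota+1\ge n-f_j=d_j\ge\dim P\ge\dim F+\deg W-1\ge f_i+\iota-1\ge2\iota-2 .$$
Since $\iota\ge3$, equality holds throughout. All the assertions follow, with $e(P)$ as the fourfold dominating $Y_j$. ∎

**Lemma 4.4.** *If such a family $W$ exists, then $X\cong Y_1\times Y_2$ or $i_X=3$.*

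*Proof.* By Lemma 4.3 and (4.1), $\lambda_1=\lambda_2=3$ and $R_1$ has length $f_1+1$.

We first show that $\varphi_1$ is equidimensional. Suppose not, and take the $\mathbb P^2$-bundle $X'\to Y'$ of (F6). Each of its fibres pushes forward to the class of a general fibre of $\varphi_1$. So its image in $X$ meets the fourfold in $\operatorname{Locus}(W)$ that dominates $Y_1$. Every component of a fibre of $\varphi_1$ contains such an image: take one through a point lying on no other component. By Lemma 4.3, all these components are surfaces, a contradiction.

By (F6), $\varphi_1$ is a $\mathbb P^2$-bundle over a smooth fourfold $Y=Y_1$. This fourfold is uniruled of Picard number one, hence Fano.

We now use minimal sections, as in [BCDD, Lemma 2.5]. Over the normalization of a rational curve $\Gamma\subset Y$, the bundle becomes $\mathbb P(\mathcal O\oplus\mathcal O(a)\oplus\mathcal O(b))$ with $a,b\ge0$. A section $\Sigma$ given by a quotient $\mathcal O$ satisfies
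$$3\le-K_X\cdot\Sigma=-K_Y\cdot\Gamma-a-b. \tag{4.3}$$
In particular, $\iota_Y\ge3$.

*Suppose $\iota_Y=3$.* By (F3) and Theorem A(1), $Y$ has a dominating family of degree $3$. For its members, $a=b=0$. The sections $\Sigma$ then give an unsplit dominating family $W'$ on $X$, not contracted by $\varphi_1$, with $(K_X-\varphi_1^*K_Y)\cdot W'=0$.

Since $\rho=2$, the manifold $X$ is not connected by chains of $W'$-curves [Ko, IV.3.13.3]. The rational quotient by $W'$ [Ko, IV.4.16] therefore gives a nonzero effective divisor $D$ with $D\cdot W'=0$. By $(*)$, the class of $W'$ is extremal, so it lies in $R_2$. Thus $m_1=0$, and Lemma 4.2 applies.

*Suppose $\iota_Y\ge4$.* Then $Y$ is $\mathbb P^4$ or $Q^4$. Its Brauer group vanishes, so $X$ is the projectivization of a vector bundle. Take $\Gamma$ to be a line. Then $C_1$ and $\Sigma$ form a $\mathbb Z$-basis of $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$, and $3\le\deg\Sigma\le5$ by (4.3).

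If $\deg\Sigma>3$, then $[\Sigma]\in R_2$ by (F1) and Lemma 4.3. So $[C_2]$ is a positive integer multiple of $[\Sigma]$, which contradicts $\lambda_2=3$. Hence both basis elements have degree $3$, and $i_X=3$. ∎

### Proof of Theorem 4.1

By Lemmas 4.3 and 4.4, we may assume that every unsplit family has its class in $R_1\cup R_2$. By Lemma 4.2, we may assume $m_1,m_2\ge1$.

Let $\Gamma'\subset Y_i$ be any rational curve. By (F5), it is the birational image of a rational curve on $X$. By (F1), that curve is numerically a sum of rational curves in $R_1\cup R_2$, at least one of which lies in $R_j$. So by (4.1),
$$L_i\cdot\Gamma'\ge\iota/\lambda_j>1/2 .$$
It follows that $C_j$ maps birationally onto a curve $\Gamma\subset Y_i^{\rm reg}$ with $L_i\cdot\Gamma=1$. It also follows that every family on $Y_i$ containing $\Gamma$ is unsplit.

By (F2) and (4.2), $\lambda_j+m_i\le d_i+1$. If equality holds, then $Y_i\cong\mathbb P^{d_i}$ and $L_i$ is the hyperplane class.

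Put $\epsilon=n+2-\lambda_1-\lambda_2\le2$. Since $d_i\le n+1-\lambda_i$, we conclude that
$$1\le m_i\le\epsilon,\qquad\text{and}\qquad m_i=\epsilon\ \Longrightarrow\ (Y_i,L_i)\cong(\mathbb P^{\lambda_j+\epsilon-1},\mathcal O(1)). \tag{4.4}$$

*Case $\epsilon=2$.* Here $\lambda_1=\lambda_2=\iota=n/2$. The class
$$K_X-\varphi_1^*K_{Y_1}-\varphi_2^*K_{Y_2}\equiv m_1L_1+m_2L_2$$
is integral. By (4.4), each $m_i$ is $1$ or $2$, and $L_i$ is integral when $m_i=2$. So $L_1+L_2$ is integral. Since $-K_X\equiv\iota(L_1+L_2)$, conclusion (3) holds.

*Case $\epsilon=1$.* By (4.4), the finite morphism $\Phi=(\varphi_1,\varphi_2)$ maps $X$ onto a divisor $D\subset\mathbb P^{\lambda_2}\times\mathbb P^{\lambda_1}$. A general fibre $F$ of $\varphi_i$ has dimension $\lambda_i-1$, and $-K_F=\lambda_iL_j|_F$. By the Kobayashi–Ochiai theorem, $(F,L_j|_F)\cong(\mathbb P^{\lambda_i-1},\mathcal O(1))$. So $\varphi_j$ maps $F$ isomorphically onto a hyperplane.

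Hence $X\to D$ is birational and $D$ has bidegree $(1,1)$. An irreducible divisor of bidegree $(1,1)$ is smooth in codimension one, hence normal. So $X\cong D$. Finally, $\lambda_i\ge\iota$ and $\lambda_1+\lambda_2=n+1\le2\iota+1$, so conclusion (2) holds. ∎

## 5. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** The manifolds in (a)–(c) have $\iota\ge r$, as one reads off from $-K_X$. For (d), see [Wa3, §2.3].

Conversely, suppose $\iota\ge r$. If $\iota>r$, then $X\cong\mathbb P^r\times\mathbb P^r$ by [Wi1, Oc2]. So assume $\iota=r$.

Since $\iota\ge(n+3)/3$, the main theorem of [NO] gives $\rho(\iota-1)\le n$, with equality only for $(\mathbb P^{\iota-1})^\rho$. Thus $\rho\ge3$ forces $X\cong(\mathbb P^2)^3$, which is in (a). So assume $\rho=2$.

If $X$ has a birational elementary contraction, then [Wa3, Theorem 1.3] says that $X$ has index $r$ or is one of the blow-ups in (d).

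Otherwise, Theorem 4.1 shows that $X$ is in (a), is in (c), or is a product $Y_1\times Y_2$. In the last case, both factors are Fano manifolds of pseudoindex at least $r$, hence of dimension at least $r-1$. There are two possibilities.

* Both factors have dimension $r$. Then each is $\mathbb P^r$ or $Q^r$. The product $Q^r\times Q^r$ is in (a), and the others are in (b).
* $X\cong\mathbb P^{r-1}\times Z$ with $\dim Z=r+1$. If $\iota_Z>r$, then $Z$ is $\mathbb P^{r+1}$ or $Q^{r+1}$, and $X$ is in (b). If $\iota_Z=r$, then $\iota_Z\ge\frac12\dim Z+1$ because $r\ge3$. Theorem A gives $i_Z=r$, so $X$ is in (a). ∎

**Proof of Corollary C.** In (1) and (2) we have $\iota_X\ge n/2+1$. So $i_X=\iota_X$ by Theorem A, and the classification by index applies.

In (3), the bound $\iota\le n/2+1$ gives $n\le8$. The case $n=8$ is [Oc2], the case $n=7$ is [Wa2, Theorem 1.4], and the case $n=6$ is Theorem B. ∎
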